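\documentclass[a4paper,12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}_3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cF}{\mathcal{F}}
\begin{document}

\title{Homologically trivial actions of automorphism groups of free groups on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a connected $m$-manifold. We prove that $\SAut(F_n)$ and $\SL_n(\Z)$ $(n\geq 3)$ have no non-trivial homologically trivial action on $M$ by homeomorphisms when $m<n-1$. For $n\geq45$ and $m<2n-4$, such an action on a closed orientable $M$ forces $H_i(M;\F)=0$ for $m-n+1<i<n-1$. These dimension bounds are sharp. We also correct a theorem of Ye on 4-manifolds and extend it to arbitrary fundamental groups.
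\end{abstract}

\section{Introduction}

Denote by $\SAut(F_n)$ the preimage of $\SL_n(\Z)$ in the automorphism group of the free group $F_n$. The topological Zimmer program predicts that an action of these groups on a compact $m$-manifold has finite image when $m<n-1$ (cf. \cite{survey}). For $C^2$ actions of $\SL_n(\Z)$, this is a theorem of Brown, Fisher and Hurtado \cite{bfh}. For homeomorphisms, the known results concern special manifolds: tori (Weinberger \cite{we}), mod 2 homology spheres and acyclic manifolds (Bridson and Vogtmann \cite{bv}), and, in the work of Ye, orientable manifolds of Euler characteristic not divisible by 6 \cite{euler} and certain aspherical manifolds (see \cite{survey}). In \cite{ye}, Ye considers homologically trivial actions on closed 4-manifolds with $H_1(M;\Z)=0$ and $b_2(M)\geq1$, and states that they are trivial for $n\geq4$.

In this article, we study homologically trivial actions in every dimension. All actions are by homeomorphisms. An action is called \emph{homologically trivial} if it is trivial on $H_*(M;\F)$. Since $\SAut(F_n)$ is perfect for $n\geq3$, this includes every action that is trivial on $H_*(M;\Z)$. Our first result needs no condition on the manifold, not even compactness.

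\begin{theorem}\label{A}
Let $M$ be a connected $m$-manifold. When $n\geq3$ and $m<n-1$, every homologically trivial action of $\SAut(F_n)$ (and so of $\SL_n(\Z)$) on $M$ is trivial.
\end{theorem}

Varghese \cite{va} proves that $\SAut(F_n)$ $(n\geq3)$ has no non-trivial representation of degree less than $n$ in characteristic different from 2. This gives the following.

\begin{corollary}
Let $n\geq 3$ and let $M$ be a connected manifold of dimension less than $n-1$. If the ring $H^*(M;\F)$ is generated by those groups $H^q(M;\F)$ which have dimension less than $n$, then every action of $\SAut(F_n)$ on $M$ is trivial.
\end{corollary}

The phenomenon observed in \cite{ye} is that homology in a middle degree lowers the critical value of $n$. Its general form is the next theorem.

\begin{theorem}\label{B}
Let $M$ be a closed connected orientable $m$-manifold, where $m<2n-4$ and $n\geq45$. Suppose that $H_i(M;\F)\neq0$ for some $i$ with
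\[ m-n+1<i<n-1. \]
Then every homologically trivial action of $\SAut(F_n)$ (and so of $\SL_n(\Z)$) on $M$ is trivial.
\end{theorem}

\begin{theorem}\label{C}
Let $M$ be a closed connected orientable 4-manifold with $H_2(M;\F)\neq0$. Every homologically trivial action of $\SAut(F_n)$ on $M$ is trivial when $n\geq5$, and also when $n=4$ and $\dim H_2(M;\F)\neq2$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(i)] The connected group $\SL_n(\mathbb{R})$ acts on $S^{n-1}\times N$ for any manifold $N$. Hence the bound in Theorem \ref{A} and both bounds on $i$ in Theorem \ref{B} are sharp. It also acts on the Grassmannian of oriented planes in $\mathbb{R}^n$, which has dimension $2n-4$ and has $H_{n-2}\neq0$ for even $n$. Hence the condition $m<2n-4$ is sharp for even $n$.
\item[(ii)] For $n=4$, this Grassmannian is $S^2\times S^2$. So the exception in Theorem \ref{C} is necessary, and Theorem 1.1 of \cite{ye} fails as stated when $n=4$ and $b_2=2$. (The proof there overlooks that distinct fixed spheres can be homologous.) Theorem \ref{C} gives all its other cases, without the assumption $H_1(M;\Z)=0$.
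\item[(iii)] The condition $n\geq45$ comes from our method, and we have not been able to remove it. Our arguments rely on torsion and say nothing about torsion-free subgroups of finite index.
\end{enumerate}
\end{remark}

The proofs use induction over the fixed point sets of elements of order three, in the manner of Bridson and Vogtmann \cite{bv}. On an arbitrary manifold, the main difficulty is to find a fixed point at all. We do this by restricting the cochain complex to a shifted cyclic subgroup with so much symmetry that the short differentials of its spectral sequence vanish. Shifted subgroups come from the work of Carlson \cite{ca} and were applied to group actions by Adem \cite{ad}; see Browder \cite{bro} for earlier restrictions on homologically trivial actions. The shape of Theorem \ref{B} is suggested by the regular $\mathrm{SO}(n)$-actions of Hsiang and Hsiang \cite{hh}.

Section 2 contains notation and basic lemmas. Section 3 gives fixed point theorems for finite subgroups. The three theorems above are proved in Section 4.

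\section{Preliminary}

Manifolds are second countable and without boundary. Cohomology is Alexander--Spanier cohomology with coefficients in $\F$, with cochain complex $C^*(X)$, and $b(X)=\dim H^*(X)$. A \emph{generalized manifold} is a connected, finite-dimensional, separable metrizable cohomology manifold over $\F$ in the sense of \cite{bo}. From now on, $X$ denotes a generalized manifold of dimension $m$, and we call an action on $X$ homologically trivial if it is trivial on $H^*(X)$.

For $P=(\Z/3)^k$, we write $H^*(P)=\F[y_1,\dots,y_k]\otimes\Lambda[\theta_1,\dots,\theta_k]$, where $y_j=\beta\theta_j$ is the Bockstein of $\theta_j$. We omit the index when $k=1$. A character of $P$ is identified with its Bockstein, a linear form in the $y_j$. The Borel spectral sequence is
\[ E_2^{p,q}=H^p(P;H^q(X))\Longrightarrow H^{p+q}_P(X). \]
We call $p$ the column and $q$ the row, and write $\cF^p$ for the filtration by columns. Suppose that $P$ and a group $W$ normalizing $P$ act homologically trivially. Then the first non-zero differential sends column $0$ into $H^*(P)^W\otimes H^*(X)$. If $|W|$ is prime to 3, the whole spectral sequence splits into isotypic parts.

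The following collects standard facts of Smith theory (cf. \cite{bo}, Chapters V and XIII, and \cite{hs}, Chapter IV).

\begin{lemma}\label{smith}
Let an elementary abelian 3-group $P$ act on $X$.
\begin{enumerate}
\item[(1)] The components of $\Fix(P)$ are generalized manifolds of even codimension, orientable if $X$ is. The codimension is positive unless $P$ acts trivially. Moreover, $b(\Fix(P))\leq b(X)$.
\item[(2)] (Borel formula) Each component of $\Fix(P)$ carries a multiset of non-zero characters, defined up to sign and called its \emph{weights}, with the following property. At a point of this component, the codimension of $\Fix(Q)$, for $Q\leq P$, is twice the number of weights that are non-trivial on $Q$. In particular, the weights of an effective action span the character group.
\item[(3)] Let $Z$ be a $P$-invariant union of components of $\Fix(Q)$ of codimension $2d$. The local cohomology sheaf of $X$ along $Z$ is constant of rank one and lies in degree $2d$. It gives a Thom class $t_Z\in H^{2d}_P(X)$, supported on $Z$, and a Gysin map $i_*$ with $i_*i^*\xi=t_Z\xi$. Let $Q\leq P'\leq P$ and $x\in Z\cap\Fix(P')$. The restriction of $t_Z$ to $H^{2d}_{P'}(x)$ is, up to sign and nilpotent elements, the product of the weights of $P'$ that are non-trivial on $Q$.
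\end{enumerate}
\end{lemma}

When $Q$ has a given generator $\sigma$ of order 3, we normalize $t_Z$ to restrict to $y^d\in H^{2d}_{\langle\sigma\rangle}(x)$ for all $x\in Z$. An element inverting $\sigma$ then sends $t_Z$ to $(-1)^d$ times the Thom class of the image of $Z$.

\begin{lemma}\label{cent}
Let a perfect group $G$ act homologically trivially on $X$ and commute with an elementary abelian 3-group $P$. Then $G$ preserves each component of $\Fix(P)$ and acts homologically trivially on it.
\end{lemma}

\begin{proof}
We show that $G$ acts trivially on $H^*(\Fix(P))$. By iteration (connectedness plays no role), we may take $P=\Z/3$. The group $G$ acts trivially on $E_2$, and hence unipotently on $H^j_P(X)$. Being perfect, it acts trivially there. For large $j$, this group is $H^j_P(\Fix(P))\cong\bigoplus_qH^q(\Fix(P))$.
\end{proof}

\begin{lemma}\label{ring}
Let the symmetric group $S_3$ act homologically trivially on $X$. In the Borel spectral sequence of $\Z/3$, we have $d_2=0$. If $m\leq6$, then $d_3$ vanishes on $H^2(X)$.
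\end{lemma}

\begin{proof}
The involution negates $y$, so $d_2=0$. Suppose that $d_3x=\theta y$ for some $x\in H^2(X)$. Then $w=\beta x$ transgresses to $\pm y^2$, which is non-zero in $E_4^{4,0}$. Thus $w\neq0$ and $d_3w=0$. Now $d_3(xw)=\theta y\,w\neq0$, and so $d_3(x^2w)=2\theta y\,xw\neq0$. This gives $H^7(X)\neq0$, a contradiction.
\end{proof}

Write $\Gamma_n=\SAut(F_n)$ and fix a basis $a_1,\dots,a_n$ of $F_n$. For $n\geq3$, the group $\Gamma_n$ is perfect and is generated by the Nielsen automorphisms, any one of which normally generates it (cf. \cite{ge,bv}). For $j\leq[n/2]$, the automorphism
\[ R_j:\ a_{2j-1}\mapsto a_{2j}^{-1},\quad a_{2j}\mapsto a_{2j}^{-1}a_{2j-1} \]
has order three. Put $T_k=\langle R_1,\dots,R_k\rangle\cong(\Z/3)^k$ and $T=T_{[n/2]}$. The group $T_k$ commutes with the copy of $\Gamma_{n-2k}$ on the remaining generators.

The transposition $s_j$ of $a_{2j-1}$ and $a_{2j}$ inverts $R_j$. Thus the permutations of the pairs $(a_{2j-1},a_{2j})$ and the even products of the $s_j$ lie in $\Gamma_n$, and they act on $T$ by signed permutations. We write $\pi$ for the exchange of the first two pairs. Let $e_n$ be the inversion of $a_n$. When $n\geq2k+1$, the involutions $\iota_j=s_je_n$ $(j\leq k)$ lie in $\Gamma_n$, so that $\Gamma_n$ contains the full group of signed permutations of $T_k$.

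\begin{lemma}\label{normal}
For $n\geq3$, each non-trivial $\sigma\in T$ normally generates $\Gamma_n$. In particular, $T$ acts effectively in every non-trivial action of $\Gamma_n$.
\end{lemma}

\begin{proof}
For even $n$, this is Proposition 3.4 of \cite{bv}. For odd $n$, we may assume that some $R_j$ occurs in $\sigma$ with exponent one. The commutator of $\sigma$ with $a_n\mapsto a_{2j-1}a_n$ multiplies $a_n$ by a primitive word in $a_{2j-1},a_{2j}$. It is therefore a Nielsen automorphism for another basis.
\end{proof}

\section{Finite group actions on manifolds}

\subsection{Shifted subgroups}

Let an elementary abelian 3-group $P$ act homologically trivially on $X$. Let $S$ be a commutative $\F$-algebra and $u$ an element of the augmentation ideal $J$ of $S[P]$, so that $u^3=0$. We denote by $H^*_u(X)$ the cohomology of the double complex
\begin{equation}\label{double}
S\otimes C^*(X)\xrightarrow{\ u\ }S\otimes C^*(X)\xrightarrow{\ u^2\ }S\otimes C^*(X)\xrightarrow{\ u\ }\cdots .
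\end{equation}
It carries two operators. The operator $y$ is the shift by two columns, so that $\cF^2=yH_u^*(X)$. The operator $\theta$ raises the column by one and is, up to sign, $1$ on even columns and $u$ on odd ones. The spectral sequence of (\ref{double}) has
\[ E_2=S[y]\otimes\Lambda[\theta]\otimes H^*(X), \]
which is generated under these operators by column $0$.

Now let $S=K$ be a finite field. We call $u$ \emph{generic} if its class in $J/J^2=K\otimes P$ lies in $K\otimes Q$ for no proper subgroup $Q$. In this case, $A=K[u]$ is isomorphic to $K[\Z/3]$ and $H^*_u(X)=\Ext_A^*(K,K\otimes C^*(X))$. We write $H^*(A)=K[y]\otimes\Lambda[\theta]$. There is a restriction map $H^*_P(X)\to H^*_u(X)$. Each non-zero character $\lambda\in H^2(P)$ restricts to a non-zero multiple of $y$, since $A$ maps isomorphically onto $K[P/\ker\lambda]$.

The cup product with a class of $H^d_P(X)$ is a morphism $C^*(X)\to C^*(X)[d]$ in the derived category of $P$-modules. These morphisms can be restricted to $A$. They make $H_u^*(X)$ a filtered module over $H^*_P(X)$, and on $E_2$ the action is given by the restriction $H^*(P)\to H^*(A)$ and the cup product of $X$. As usual, a class supported on a closed invariant set $Z$ annihilates the kernel of $H^*_u(X)\to H^*_u(Z)$.

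\begin{lemma}\label{local}
If $u$ is generic and $\Fix(P)=\emptyset$, then $H^j_u(X)=0$ for large $j$.
\end{lemma}

\begin{proof}
Put $N=K[P]\otimes_AK$. As $K[P]$ is free over $A$, we have $H^*_u(X)\cong H^*_P(X;N^*)$, where $N^*$ is the dual module. Any basis of $J/J^2$ lifts to generators of $K[P]$ as a truncated polynomial algebra. So genericity implies that $N$ and $N^*$ are free over $K[Q]$ for each proper subgroup $Q$. The Leray spectral sequence over $X/P$ has stalks $H^q(P_x;N^*)$, which vanish for $q>0$. Hence $H^j_u(X)=0$ for $j>\dim X/P$.
\end{proof}

\subsection{Group actions of $H\rtimes\Z/2k$}

Let $k$ be prime to 3 and let $\zeta$ be a primitive $2k$-th root of unity over $\F$. Put $K=\F(\zeta)$ and $G_k=H\rtimes\langle c\rangle$, where $H$ is the additive group of $K$ and $c$ is multiplication by $\zeta$. For example, $G_1=S_3$. When $n\geq2k+1$, we embed $G_k$ in $\Gamma_n$ by taking for $c$ the signed cycle $R_1\mapsto\cdots\mapsto R_k\mapsto R_1^{-1}$ and for $H$ a summand of $T_k\cong\F[z]/(z^k+1)$. For $k\leq2$, we have $H=T_k$.

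Since $c$ has order prime to 3, there is $u\in J\setminus J^2$ in $K[H]$ with $cuc^{-1}=\zeta u$. It is generic because $H$ is irreducible. The element $c$ acts on the spectral sequence of $u$, multiplying $\theta$ by $\zeta^{-1}$ and $y$ by $\zeta^{-3}$. When $k\equiv1\bmod3$, the invariants of $H^*(A)$ therefore lie in the degrees congruent to $0$ or $\rho=(8k+1)/3$ modulo $4k$. For a homologically trivial action of $G_k$, it follows that
\begin{equation}\label{short}
d_r=0\quad\text{for }r<\rho=(8k+1)/3.
\end{equation}

\begin{theorem}\label{line}
Let $k\equiv1\bmod3$ and let $G_k$ act homologically trivially on $X$, with $H$ acting non-trivially.
\begin{enumerate}
\item[(1)] If $m\leq4k-2$, then $H$ has a fixed point.
\item[(2)] Every component of $\Fix(H)$ has codimension at least $2k$. If equality holds for one of them, then there are at most two components, and $\langle c\rangle$ permutes them transitively.
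\end{enumerate}
\end{theorem}

\begin{proof}
(1) The invariant class $y^{2kj}$ can only be hit by a differential $d_r$ with $\rho\leq r\leq m+1<4k$, from an invariant class in column $4kj-r$. This requires $r=4k-\rho$, which is less than $\rho$. So $y^{2kj}\neq0$ for all $j$, and Lemma \ref{local} applies.

(2) Let $Z$ be a component of codimension $2d$ with $0<d\leq k$. Denote by $\chi$ the faithful character by which $\langle c\rangle$ acts on $y$. Restriction to points gives a map $\Phi$ from $H^{2d}_u(X)$ to the space of $H^{2d}(A)$-valued functions on the set of components.

As $2d<\rho$, each $a\in H^q(X)$ with $q<2d$ lifts to an invariant class $\tilde a\in H^q_u(X)$. So $\cF^1H^{2d}_u(X)$ is spanned by classes $y^j\tilde a$ and $\theta y^j\tilde a$, and $c$ acts trivially on $H^{2d}_u(X)/\cF^1$. The classes $\theta y^j\tilde a$ are killed by $\Phi$, since $\tilde a$ then has odd degree. Hence the only characters in the image of $\Phi$ are $\chi^j$ with $0\leq j\leq d$, and the $\chi^d$-part of the image consists of constant functions.

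On the other hand, $\Phi(t_Z)$ is non-zero and supported at $Z$. Let $e$ be the order of the stabilizer of $Z$ in $\langle c\rangle$. The translates of $\Phi(t_Z)$ span a module containing all the characters $\chi^{d+le}$, $l\in\Z$. Its $\chi^d$-part is constant, so the orbit of $Z$ contains every component.

If $e<2k$, then $d<d+e\leq2k$. This forces $d+e=2k$, that is, $d=e=k$. If $e=2k$, the weights of $Z$ are permuted by $c$. Every orbit of $\langle c\rangle$ on non-zero characters up to sign has $k$ elements, so again $d=k$.
\end{proof}

\begin{lemma}\label{six}
Let $\Gamma_n$ $(n\geq4)$ act homologically trivially on $X$, where $m\leq6$. Then every class in $H^q(X)$ with $q\leq2$ lifts to $H^q_{T_2}(X)$. If $n\geq5$, then $T_2$ has a fixed point.
\end{lemma}

\begin{proof}
The group $\langle s_1s_2,\pi\rangle$ has no invariants in $H^2(T_2)$, so $d_2=0$. Its invariants in $H^3(T_2)$ are spanned by $\theta_1y_1+\theta_2y_2$ and $\theta_1y_2+\theta_2y_1$, and they are detected on $\langle R_1\rangle$ and $\langle R_1R_2\rangle$. Both subgroups are inverted by $s_1s_2$. Lemma \ref{ring} shows that $d_3$ vanishes on $H^2(X)$, which proves the first claim.

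For $n\geq5$, consider $G_2$ and regard $C=K\otimes C^*(X)$ as a complex over $B=A\rtimes\langle c\rangle$. By the first claim, the truncation $\tau_{\leq2}C$ is the direct sum of its cohomology groups in the derived category of $B$. Thus it retracts onto $H^0(C)=K$. The obstruction to extending a retraction from $\tau_{\leq q-1}C$ to $\tau_{\leq q}C$ lies in $\Ext_B^{q+1}(H^q(C),K)$. This group vanishes for $3\leq q\leq6$, because the invariants of $H^*(A)$ lie in degrees $0,3,8,11,\dots$. So $H^*(A)$ injects into $H^*_u(X)$, and Lemma \ref{local} applies.
\end{proof}

\subsection{High rank case}

To obtain a fixed point of the whole group $T_k$, we use a family of shifted subgroups.

\begin{lemma}\label{roots}
Let $k\geq7$ and $k\equiv1\bmod3$. Let $\pm\alpha_1,\dots,\pm\alpha_k$ be the roots of $f(Y)=Y^{2k}+bY^6+a$ over the rational function field $\F(a,b)$. Then $\alpha_1,\dots,\alpha_k$ are linearly independent over $\F$.
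\end{lemma}

\begin{proof}
The polynomial $f$ is irreducible, and it is separable since $f'=2kY^{2k-1}$. Let $E$ be an algebraic closure of $\F(b)$. By Hensel's lemma, $2k-6$ of the roots lie in $E[[a]]$. The other six are the roots of an Eisenstein polynomial and have leading term $\pm(-a/b)^{1/6}$. Number the roots so that $\alpha_1,\alpha_2,\alpha_3$ are three of these with the same leading term. The Galois group over $E((a))$ is transitive on the six roots. So it contains an element $\gamma$ permuting $\alpha_1,\alpha_2,\alpha_3$ cyclically, and an element taking this triple to its negative.

Suppose that $\sum c_j\alpha_j=0$ is a non-trivial relation. By irreducibility, we may assume $c_1\neq0$. The element $c_1\alpha_1+c_2\alpha_2+c_3\alpha_3$ lies in $E((a))$. If $c_1=c_2=c_3$, it is conjugate to its negative, and so is zero. Otherwise, we apply $\gamma-1$ once or twice. In both cases we obtain $\alpha_1+\alpha_2+\alpha_3=0$.

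Thus $\alpha_2=\alpha_1(1+x)$ and $\alpha_3=\alpha_1(1-x)$, where $x\neq0$ has positive valuation. Put $l=1-2k$. Since $\partial\alpha_j/\partial a=-\alpha_j^{l}/2k$, differentiating the relation gives
\[ 0=1+(1+x)^l+(1-x)^l=l(l-1)x^2+O(x^4). \]
This is impossible, as $l\equiv2\bmod3$.
\end{proof}

\begin{theorem}\label{family}
Let $n\geq45$ and let $\Gamma_n$ act homologically trivially on $X$. Suppose that $H^i(X)\neq0$ for some $i$ with $m-n+1<i<n-1$. Then $T_k$ has a fixed point for some $k\geq(n-6)/2$.
\end{theorem}

\begin{proof}
Take the largest $k\equiv1\bmod3$ with $2k+1\leq n$. Then $k\geq22$ and $n\leq2k+6$. Let $S=\F[\alpha_1,\dots,\alpha_k]$, with the $\alpha_j$ as in Lemma \ref{roots}. This is a graded domain with $\deg\alpha_j=1$, $\deg a=2k$ and $\deg b=2k-6$. It is integral over the normal ring $\F[a,b]$, which is therefore the ring of invariants of the Galois group of $f$. Put
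\[ u=\sum_j\alpha_j(R_j-R_j^{-1})\in S[T_k]. \]
An element of the Galois group is a signed permutation of the $\alpha_j$. Combined with the same signed permutation of the $R_j$, realized in $\Gamma_n$, it fixes $u$ and so acts on (\ref{double}).

Let $d_r$ be the first non-zero differential. It is non-zero on column $0$, where it is a matrix over $S$. The entries of this matrix are invariant, because the action is homologically trivial. They are homogeneous of degree $D=3j$ if $r=2j$, and of degree $D=3j+1$ if $r=2j+1$. But $\deg a\equiv\deg b\equiv2\bmod3$. So every monomial in the entries is at least quadratic in $a,b$, and
\[ r\geq2D/3\geq(8k-24)/3>2k+5\geq n-1. \]

By Lemma \ref{roots}, we can invert the non-zero $\F$-linear combinations of the $\alpha_j$ and divide by a maximal ideal. This gives a map from $S$ to a finite field $K$, under which $u$ becomes generic. By naturality, $d_r=0$ for $r\leq n-1$ over $K$ as well. A differential leaving row $i$ has $r\leq i+1\leq n-1$, and one entering it has $r\leq m-i+1\leq n-1$. So row $i$ survives in every column, and Lemma \ref{local} gives a fixed point.
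\end{proof}

\section{Actions of automorphism groups of free groups}

In this section, every action of $\Gamma_n$ is homologically trivial. By Lemma \ref{cent}, when $n-2j\geq3$ the same holds for the action of $\Gamma_{n-2j}$ on each component of the fixed point set of a subgroup of $T_j$. We use this without further comment.

\subsection{Manifolds of small dimension}

\begin{proof}[Proof of Theorem \ref{A}]
We prove the theorem for all generalized manifolds $X$, by induction on $n$. Suppose that the action is non-trivial and $m\leq n-2$.

We first show that $R_1$ has a fixed point. For $n\leq4$, this is Theorem \ref{line}(1) with $k=1$. For $5\leq n\leq8$, it is Lemma \ref{six}. For $n\geq9$, take the largest $k\equiv1\bmod3$ with $2k+1\leq n$, so that $n\leq2k+6\leq4k$. By Theorem \ref{line}, the subgroup $H\leq T_k$ has a fixed component $Z$, and
\[ \dim Z\leq m-2k\leq(n-2k)-2. \]
In particular, $n-2k\geq2$. If $n-2k\geq3$, then $\Gamma_{n-2k}$ acts trivially on $Z$ by induction. If $n-2k=2$, then $Z$ is a point of codimension $2k$. So $\Fix(H)$ has at most two components, and the element $R_{k+1}$ of order three fixes $Z$. In both cases, the conjugate $R_{k+1}$ of $R_1$ has a fixed point.

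Now let $Z$ be a component of $\Fix(R_1)$. Then $\dim Z\leq n-4$, which excludes $n=3$. If $n=4$, then $Z$ is a point fixed by $R_2$, by Theorem \ref{line}(2) as before. If $n\geq5$, then $\Gamma_{n-2}$ acts trivially on $Z$ by induction. Thus $T$ has a fixed point. Lemmas \ref{normal} and \ref{smith}(2) give $m\geq2[n/2]\geq n-1$, a contradiction.
\end{proof}

\subsection{Fixed point sets of codimension two}

\begin{lemma}\label{two}
Let $S_3=\langle\sigma,s\rangle$ act homologically trivially on $X$, where $\sigma$ has order three, and suppose that $Z=\Fix(\sigma)$ has a component of codimension two.
\begin{enumerate}
\item[(1)] The set $Z$ is connected or has two components exchanged by $s$. Moreover, $t_Z=y+\theta h$ for an $s$-invariant $h\in H^1_{\langle\sigma\rangle}(X)$.
\item[(2)] Suppose further that $X$ is compact and orientable and that $b(Z)=b(X)$. Let $\pm$ denote the eigenspaces of $s$. Then the Gysin map and the restriction form an exact sequence
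\[ 0\to H^{q-2}(Z)^-\to H^q(X)\to H^q(Z)^+\to0. \]
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (1) is Theorem \ref{line}(2). The class $t_Z$ is negated by $s$, so it lies in $\cF^1$. Since $d_2=0$, it has the stated form.

In (2), the spectral sequence degenerates. For $z\in H^q(Z)^+$, the equivariant class $i_*z$ is negated by $s$. So $i_*z=\theta a+ya'$ for some $a,a'\in H^*_{\langle\sigma\rangle}(X)$. Its restriction to $Z$ is $(y+\theta h)z$. Comparing the coefficients of $y$ shows that $z$ is the restriction of a class of $H^q(X)$. Thus the last map is onto.

The involution $s$ preserves the orientation of $X$ and reverses that of $Z$. So Poincar\'e duality pairs $H^*(Z)^+$ with $H^*(Z)^-$, and the first map is injective, being the transpose of the last. The composite is zero because $t_Z$ has zero image in $H^2(X)$. Exactness now follows from $b(Z)=b(X)$.
\end{proof}

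Call an action of $\Gamma_n$ $(n\geq3)$ \emph{standard} if $\Fix(R_1)$ has a component of codimension two. Put $X_j=\Fix(T_j)$ and $X_0=X$.

\begin{lemma}\label{chain}
For a standard action and $1\leq j\leq(n-1)/2$, the set $X_j$ has one or two components, of codimension $2j$. It is connected if $n-2j\geq2$. The action of $\Gamma_{n-2j}$ on $X_j$ is standard if $n-2j\geq3$.
\end{lemma}

\begin{proof}
By induction, it suffices to treat $j=1$, where the first claim is Lemma \ref{two}(1).

Let $n\geq4$ and suppose that $X_1$ has two components, with Thom classes $t',t''\in H^2_{T_2}(X)$. They are exchanged by $s=s_1s_2$, so $a=t'-t''$ is $s$-invariant. The class $a-\pi^*a$ is $s$-invariant and lies in $\cF^1$. Hence it is a multiple of $\theta_1\theta_2$. Since $T_2$ acts effectively, it cannot fix a component of codimension two, so there is a point $x\in X_1\setminus\Fix(R_2)$. In $H^2_{\langle R_1\rangle}(x)$, the class $a$ restricts to $\pm y$, while $\pi^*a$ and $\theta_1\theta_2$ restrict to zero. This is a contradiction.

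Let $n\geq5$. The Thom class of $\Fix(R_2)$ is $y+\theta h\in H^2_{\langle R_2\rangle}(X)$. It does not vanish on $X_1$, since $d_2=0$ for the action of $\langle R_2,\iota_2\rangle\leq\Gamma_{n-2}$ on $X_1$. Hence $X_2\neq\emptyset$. At a point of $X_2$, the weights span, and each of $y_1,y_2$ occurs in exactly one of them. So the weights are $y_1$ and $y_2$, and the action on $X_1$ is standard.
\end{proof}

\begin{lemma}\label{betti}
For a standard action with $n\geq9$ and $X$ compact, we have $b(X_4)=b(X)$.
\end{lemma}

\begin{proof}
Let $t_j\in H^2_{T_4}(X)$ be the Thom class of $\Fix(R_j)$. It is negated by $\iota_j$ and fixed by the other sign changes. So $t_j=y_j+\theta_jh$, where $h$ is the unique sign-invariant lift of a class in $H^1(X)$. The permutations show that $h$ does not depend on $j$. Since $h^2=0$, we obtain
\[ t=t_1t_2t_3t_4=e+\omega h,\qquad e=y_1y_2y_3y_4,\quad\omega=\sum_j\theta_j\prod_{l\neq j}y_l. \]
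Restrict to $H\leq G_4$ and to its shifted subgroup $A$. Each $y_j$ is non-trivial on $H$, so $e$ restricts to a non-zero multiple of $y^4$. The class $\omega$ restricts to zero, because $c$ negates $\omega$ but multiplies $\theta y^3$ by $\zeta^{-10}\neq-1$.

Let $L$ be the kernel of $H^*_u(X)\to H^*_u(X_4)$. As $t$ is supported on $X_4$, we have $tL=0$. Suppose that $L\neq0$. Multiplication by $y$ is injective on $H^*_u(X_4)$, so dividing by a power of $y$ produces $\xi\in L\setminus\cF^2$. After replacing $\xi$ by $h\xi$ if necessary, we also have $h\xi\in\cF^2$. Then $\omega h\xi\in\cF^{10}$. The leading term of $e\xi$ lies in column 8 or 9, and it is non-zero, since by (\ref{short}) no differential hits a column below 11. So $t\xi\neq0$, a contradiction.

Thus $L=0$ and $y$ is injective on $H^*_u(X)$. Hence $H_u^*(X)$ maps onto the cohomology of the first two columns of (\ref{double}), and the spectral sequence degenerates. Comparing dimensions in a high degree gives $b(X)\leq b(X_4)$. The reverse inequality is Lemma \ref{smith}(1).
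\end{proof}

\begin{theorem}\label{gap}
Let $n\geq9$ and let $\Gamma_n$ have a standard action on a compact orientable $X$. Then $H^i(X)=0$ for $m-n+1<i<n-1$.
\end{theorem}

\begin{proof}
Put $r=[(n-1)/2]$. Applying Lemma \ref{betti} to $X_0,\dots,X_{r-4}$ and using Lemma \ref{smith}(1), we find that $b(X_j)=b(X)$ for all $j\leq r$. So Lemma \ref{two}(2) applies to each pair $X_j\subset X_{j-1}$. Write $H^*(X_j)^\pm$ for the eigenspaces of $\iota_j$.

We claim that $\iota_j$ and $\iota_{j+1}$ agree on $H^*(X_{j+1})$ for $1\leq j<r$. By Lemma \ref{chain}, we may assume $j=1$. Let $z\in H^*(X_2)$ satisfy $\iota_1z=-z$ and $\iota_2z=z$. Then $z$ extends to a class in $H^*(X_1)^-$. Let $a\in H^*(X)$ be the Gysin image of this extension. The class $a$ vanishes on $X_1$. As $\pi^*a=a$, it also vanishes on $X_1'=\Fix(R_2)$. But the Thom class of $X_1$ in $X$ restricts to that of $X_2$ in $X_1'$. So $a|_{X_1'}$ is the Gysin image of $z$, and Lemma \ref{two}(2) for $X_2\subset X_1'$ gives $z=0$. The opposite pair of signs is excluded by applying $\pi$. This proves the claim.

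The exact sequence for $X_{j+1}\subset X_j$ commutes with $\iota_j$. So the claim gives $H^q(X_j)^+\cong H^q(X_{j+1})^+$ and $H^q(X_j)^-\cong H^{q-2}(X_{j+1})^-$. Therefore,
\[ H^i(X)\cong H^i(X_r)^+\oplus H^{i-2r}(X_r)^-. \]
If $n$ is odd, then $2r=n-1$ and $\dim X_r=m-n+1$, and we are done. If $n$ is even, then $2r=n-2$, and $X_r$ is connected of dimension $m-n+2$, with its orientation reversed by $\iota_r$. So $H^0(X_r)^-$ and $H^{m-n+2}(X_r)^+$ vanish, and we are done again.
\end{proof}

\subsection{Fixed point sets of codimension four}

\begin{lemma}\label{five}
In an action of $\Gamma_5$ on $X$, no fixed point of $T_2$ has exactly the two weights $y_1+y_2$ and $y_1-y_2$.
\end{lemma}

\begin{proof}
Let $Z$ be a component of $X_2$ with these weights. It is a component of both $\Fix(R_1)$ and $\Fix(R_2)$. By Lemmas \ref{cent} and \ref{normal}, it is fixed pointwise by the copies of $\Gamma_3$ on $a_3,a_4,a_5$ and on $a_1,a_2,a_5$. These generate $\Gamma_5$, by the commutator relations among the Nielsen automorphisms. Being perfect, $\Gamma_5$ acts trivially on the rank one local cohomology sheaf along $Z$. So $\pi$ fixes $t_Z$. But $t_Z$ restricts at a point to $\pm(y_1^2-y_2^2)$ modulo nilpotent elements, and $\pi$ negates this class.
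\end{proof}

\begin{lemma}\label{four}
Let $\Gamma_n$ $(n\geq10)$ act on $X$. If $\Fix(R_1)$ has a component of codimension four, then $m\geq2n-4$.
\end{lemma}

\begin{proof}
Put $N=[n/2]\geq5$. Let $Z_j$ be the union of the components of $\Fix(R_j)$ of codimension four, with Thom class $t_j\in H^4_T(X)$. The invariants of the even sign changes in $H^p(T)$, for $1\leq p\leq4$, are spanned by the $\theta_jy_j$ and the $y_j^2$. The class $t_1-t_2$ is invariant under these sign changes and is negated by $\pi$. Hence it equals $(\theta_1y_1-\theta_2y_2)h+\kappa(y_1^2-y_2^2)$, where $\kappa\in\F$ and $h\in H^1_T(X)$ is invariant.

The element $R_2$ does not fix $Z_1$ pointwise. Otherwise, Lemma \ref{normal} would show that $\Gamma_{n-2}$, and so $T$, fixes $Z_1$ pointwise, which is impossible in codimension four. Restricting to $\langle R_1\rangle$ at a point of $Z_1\setminus\Fix(R_2)$ gives $\kappa=1$. By symmetry,
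\begin{equation}\label{diff}
t_j-t_l=(\theta_jy_j-\theta_ly_l)h+y_j^2-y_l^2\quad\text{for all }j,l.
\end{equation}

Let $Y$ be a component of $X_{j-1}$, where $j<N$. We claim that $Y$ meets $Z_j$. The group $\Gamma_{n-2j+2}$ acts on $Y$ and contains $s=s_js_{j+1}$ and the exchange $\pi'$ of the pairs $j$ and $j+1$. If $Y$ misses $Z_j$, it also misses $Z_{j+1}$. Then the right side of (\ref{diff}), with $l=j+1$, vanishes in $H^4_P(Y)$, where $P=\langle R_j,R_{j+1}\rangle$. In the spectral sequence for $P$ and $Y$, we have $d_2=0$ as in Lemma \ref{six}. The part of this spectral sequence that is fixed by $s$ and negated by $\pi'$ is zero in columns 0 and 1, so its columns 3 and 4 are not hit. Column 3 shows that $h$ has zero image in $H^1(Y)$. Then $h|_Y=0$, since $h$ is $s$-invariant. Column 4 now gives $y_j^2=y_{j+1}^2$, which is absurd.

By the claim, there is a point $x\in Z_1\cap\cdots\cap Z_{N-1}$. Restrict (\ref{diff}) to $T_{N-1}$ at $x$, modulo nilpotent elements. We find a quadratic form $\varphi$ such that, for each $j<N$, the form $\varphi+y_j^2$ is the product of the two weights involving $y_j$. By our normalization, $\varphi$ has no square terms. The case $j=1$ shows that $\varphi$ is a polynomial in at most three linear forms. As $N-1\geq4$, some $y_j$ is outside their span, and so $\operatorname{rank}\varphi+1=\operatorname{rank}(\varphi+y_j^2)\leq2$. A form of rank at most one with no square terms is zero. Thus the weights at $x$ are $y_1,\dots,y_{N-1}$, each taken twice. The component $Y$ of $X_{N-1}$ through $x$ therefore has dimension $m-4(N-1)$. This proves the lemma for even $n$.

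Suppose that $n$ is odd and $m<2n-4$. Then $\dim Y\leq1$, and $\Gamma_3$ acts trivially on $Y$ by Theorem \ref{A}. So $T$ and $\iota_N$ fix $x$. Some weight of $T$ at $x$ involves $y_N$. Applying $\iota_N$, we see that for some $j<N$ the two weights involving $y_j$ are $y_j\pm y_N$. The component through $x$ of the fixed point set of $\langle R_l:l\neq j,N\rangle$ now contradicts Lemma \ref{five}.
\end{proof}

\subsection{Proofs of Theorems \ref{B} and \ref{C}}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that the action is non-trivial. By Theorem \ref{gap} and Lemma \ref{four}, every component of each $\Fix(R_j)$ has codimension at least six.

Theorem \ref{family} gives a point fixed by $T_k$, where $6k\geq3n-18>m$. Let $Y_j$ be the component of $\Fix(T_j)$ through this point, with $Y_0=M$. Let $l\leq k$ be the first index for which $Y_l$ has codimension at most four in $Y_{l-1}$. Then $l\geq2$ and $6(l-1)\leq m\leq2n-5$. Put $Y=Y_{l-1}$ and $n'=n-2(l-1)$, so that $n'\geq(n+5)/3>16$. If the codimension is four, Lemma \ref{four} gives $m\geq6(l-1)+2n'-4\geq2n-4$, which is false. So the action of $\Gamma_{n'}$ on $Y$ is trivial or standard. Put $r=[n'/2]$ in the first case and $r=[(n'-1)/2]$ in the second.

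By Lemma \ref{chain}, the fixed point set of $\langle R_l,\dots,R_{l+r-1}\rangle$ in $Y$ has one or two components. Let $W\leq\Gamma_{n'}$ be generated by the even sign changes and the even permutations of these $r\geq8$ elements. Having no subgroup of index two, $W$ preserves each component and permutes its $T_{l+r-1}$-weights. The $W$-orbit of a non-zero vector in $\F^r$ has $2r$ elements if the vector has one non-zero coordinate, and more than $2r$ elements otherwise.

At least three weights involve $y_l$, and at most one of these is trivial on $T_{l-1}$. So some weight involves both $y_l$ and an earlier variable. Its orbit shows that one of the inclusions $Y_j\subset Y_{j-1}$ with $j<l$ has codimension at least $4r$. Hence
\[ m\geq6(l-2)+4r+\dim Y. \]
In the standard case, $4r\geq2n'-4$, and $\dim Y\geq n'-1$ by Theorem \ref{A}. This gives $m\geq3n-11>2n-5$, a contradiction.

In the trivial case, $4r\geq2n'-2$ gives $m\geq2n+2l-10$, and so $l=2$. If there were exactly $2r$ weights, they would be the $y_1\pm y_j$ with $2\leq j\leq r+1$, and only two would involve $y_2$. So $m\geq4r+2\geq2n-4$, again a contradiction.
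\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $\Gamma_n$ $(n\geq4)$ acts non-trivially. By Lemma \ref{six}, the classes of $H^2(M)$ lift to $H^2_{T_2}(M)$. By Poincar\'e duality, so does the top class. Integration over $M$ shows that $H^*_{T_2}(M)$ has a free summand over $H^*(T_2)$. So $T_2$ has a fixed point $x$, by the localization theorem. There are exactly two weights at $x$, and they are independent.

Let $\sigma$ generate the kernel of one of these weights. Lemma \ref{two}(1) applies to $Z=\Fix(\sigma)$ with $s=s_1s_2$. For $a\in H^2(M)$, write the restriction to $Z$ of its $s$-invariant lift $\tilde a\in H^2_{\langle\sigma\rangle}(M)$ as $a_2+\theta a_1+ya_0$. Then $a_2\in H^2(Z)^+$ and $a_0\in H^0(Z)^-$. Since $t_Z=y+\theta h$ and $\theta^2=0$, we have
\[ y\int_Maa'=\int_Mt_Z\,\tilde a\,\tilde a'=\int_Z\tilde a\,\tilde a'=y\int_Z(a_2a_0'+a_0a_2'). \]
The intersection form is non-degenerate and non-zero. So $H^0(Z)^-\neq0$, that is, $Z$ has two components. The form then factors through a space of dimension two, and $\dim H^2(M)\leq2$.

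Let $t',t''$ be the Thom classes of the two components. The class $t'-t''$ is non-zero and $s$-invariant, so its image $a\in H^2(M)$ is non-zero. Since $t't''=0$ and $t'+t''$ has zero image, we get $a^2=0$. Therefore, $\dim H^2(M)=2$.

Finally, Lemma \ref{chain} shows that the disconnected set $Z$ is neither $\Fix(R_1)$ nor $\Fix(R_2)$. This holds for both weights at $x$, which must therefore be $y_1+y_2$ and $y_1-y_2$. Lemma \ref{five} excludes $n\geq5$.
\end{proof}

\end{document}
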